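\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Id}{\mathbf I_d}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\bal}{bal}

\title{An optimal multivariate Berry--Esseen theorem\\ for monotone sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal dependence on the dimension in the central limit theorem over all monotone subsets of $\R^d$. For normalized sums of $n$ independent isotropic vectors of length $O(\sqrt d)$, the worst-case error is of order $\min\{1,d/\sqrt n\}$. The bound comes from a Gaussian coupling which is valid in every norm: outside an event of probability $O(d/\sqrt n)$, the coupling error is at most the vector balancing constant of the differences of the summands. In the maximum norm, the error is of the size of a single summand, with no logarithmic factor. Both this size and the exceptional probability are of optimal order. The proof combines Stein's method with linear programs with random costs.
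\end{abstract}

\section{Introduction and results}
\label{sc:Intro}

Let $X_1,\ldots,X_n$ be independent centered random vectors in $\R^d$ whose sum $W$ has covariance matrix $\Id$, and let $Z$ be a standard normal vector in $\R^d$. Write $|x|$ for the Euclidean norm and $\|x\|_\infty$ for the maximum norm. We measure the size of the summands by a number $a$ such that
\begin{equation}
\label{eq:a}
\max_i\E|X_i|^2\le a^2
\qquad\text{and}\qquad
\sup_{|u|=1}\sum_{i=1}^n\E\bigl[|X_i|^2\langle X_i,u\rangle^2\bigr]\le a^2 .
\end{equation}
This holds if $|X_i|\le a$ for all $i$, but boundedness is not needed. For instance, let the $X_i$ be copies of $\xi/\sqrt n$, where $\E\langle\xi,u\rangle^4\le K^2$ for all unit vectors $u$. By the Cauchy--Schwarz inequality, \eqref{eq:a} then holds with $a=K\sqrt{d/n}$.

A set $A\subseteq\R^d$ is called \emph{monotone} if $x\in A$ and $y\ge x$ coordinatewise imply $y\in A$. Denote by $\mathcal M_d$ the class of all monotone Borel sets. Our subject is the quantity
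\[
\Delta(W):=\sup_{A\in\mathcal M_d}\bigl|\P(W\in A)-\P(Z\in A)\bigr| .
\]
It is the largest Kolmogorov distance between $T(W)$ and $T(Z)$ over all statistics $T$ which are non-decreasing in every coordinate. Order statistics, min--max statistics and first-passage times are of this kind, and their level sets are usually not convex.

For fixed $d$ and identically distributed summands, the general estimates of Bhattacharya and Ranga Rao~\cite{BR} give the rate $n^{-1/2}$. The problem is to find the dependence on $d$. For other classes of sets, this problem has a long history. For convex sets, Bentkus~\cite{Ben} obtains the factor $d^{1/4}$ in front of the third moments, Fang and Koike~\cite{FK} give a fourth-moment bound, and Ling~\cite{Ling} removes the factor from Bentkus's bound. For rectangles, Chernozhukov, Chetverikov and Kato~\cite{CCK} show that the dependence is logarithmic; see also \cite{CCKK}.

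For monotone sets, the optimal order has, to our knowledge, been open. The available route goes through Gaussian couplings, which originate with Yurinskii~\cite{Yur}; see Cattaneo, Masini and Underwood~\cite{CMU} for versions in $\ell_p$-norms. In the Euclidean norm, Zhai~\cite{Zhai} and Eldan, Mikulincer and Zhai~\cite{EMZ} reach the optimal order up to logarithms, and Bonis~\cite{Bon} removes the logarithms. For identically distributed summands with $a\asymp\sqrt{d/n}$, his coupling satisfies $\E|W-Z|^2=O(d^2/n)$. Combining this with Chebyshev's inequality and a shift along $(1,\ldots,1)$ gives $\Delta(W)=O((d^3/n)^{1/3})$. The requirement $d^3=o(n)$ arises because the Euclidean error, which cannot be improved, is used as a bound on a single coordinate.

We show that the correct requirement is $d^2=o(n)$, and we obtain the exact rate.

\begin{theorem}
\label{th:Mono}
Under \eqref{eq:a}, we have
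\[
\Delta(W)\le 18000\,a\sqrt d .
\]
\end{theorem}

For $a=K\sqrt{d/n}$, the right-hand side equals $18000\,Kd/\sqrt n$. Behind this estimate is a coupling in the maximum norm whose error is a constant multiple of $a$.

\begin{theorem}
\label{th:Sup}
Under \eqref{eq:a}, the vectors $W$ and $Z$ can be coupled so that
\[
\P\bigl(\|W-Z\|_\infty>227\,a\bigr)\le 17500\,a\sqrt d .
\]
\end{theorem}

We have made no effort to optimize the constants. Apart from them, neither theorem can be improved.

\begin{proposition}
\label{pr:Lower}
\leavevmode
\begin{enumerate}
\item[(1)] Let each $X_i$ be uniformly distributed over the $2d$ vectors $\pm ae_j$, where $a=\sqrt{d/n}$ and $e_1,\ldots,e_d$ is the standard basis. Then
\[
\Delta(W)\ge\frac1{20}\min\Bigl\{1,\frac d{\sqrt n}\Bigr\}.
\]
If $a\le1$, then every coupling satisfies $\P(\|W-Z\|_\infty>a/4)\ge1/3$.
\item[(2)] For every $K>0$, there are $c>0$ and $m_0$ with the following property. For all $d\ge1$ and all integers $m\ge m_0$, there is a sum $W$ as above with $|X_i|\le a:=\sqrt{2/m}$, such that every coupling satisfies
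\[
\P\bigl(\|W-Z\|_\infty>Ka\bigr)\ge c\min\{1,a\sqrt d\}.
\]
\end{enumerate}
\end{proposition}

The proof is given in Section~\ref{sc:Mono}.

Theorem~\ref{th:Sup} is a special case of a result for an arbitrary norm $\|\cdot\|$ on $\R^d$. For a set $\mathcal V\subseteq\R^d$, define its \emph{balancing constant} by
\[
\bal(\mathcal V):=\sup_{m\ge1}\ \sup_{v_1,\ldots,v_m\in\mathcal V}\ \min_{\varepsilon\in\{-1,1\}^m}\Bigl\|\sum_{i=1}^m\varepsilon_iv_i\Bigr\| .
\]
Let $\mathcal D$ be the set of all differences $x'-x$ with $|x'-x|\le8a$, where $x$ and $x'$ lie in the support of one and the same summand. Our main result reads as follows.

\begin{theorem}
\label{th:Norm}
Assume \eqref{eq:a}. For every norm on $\R^d$, the vectors $W$ and $Z$ can be coupled so that
\[
\P\bigl(\|W-Z\|>\bal(\mathcal D)\bigr)\le17500\,a\sqrt d .
\]
\end{theorem}

Sections~\ref{sc:Shift} and~\ref{sc:Coupling} contain the proof. The idea is to couple one half of the summands with a normal vector in the Euclidean norm, and to correct the resulting error by changing a small number of summands in the other half. The main difficulty is to choose these summands so that the change is hardly visible in total variation.

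\begin{corollary}
\label{co:Cone}
Assume \eqref{eq:a}. Let $\mathcal C$ be a closed convex cone containing the ball $\{x;\|x-b\|\le1\}$, and let $A$ be a Borel set with $A+\mathcal C\subseteq A$. Then
\[
\bigl|\P(W\in A)-\P(Z\in A)\bigr|\le17500\,a\sqrt d+\frac{|b|\bal(\mathcal D)}{\sqrt{2\pi}} .
\]
\end{corollary}

For the maximum norm, the balancing constant is bounded by the recent solution of the Koml\'os conjecture.

\begin{theorem}[Guo, Fang and Lu~\cite{GFL}]
\label{th:Komlos}
If $v_1,\ldots,v_m\in\R^d$ and $|v_i|\le1$, then there are signs $\varepsilon_i$ such that $\|\sum_i\varepsilon_iv_i\|_\infty\le9\pi$.
\end{theorem}

We state this with a convenient constant. For completeness, Section~\ref{sc:Mono} includes the short proof due to Karingula and Lovett~\cite{KL}.

\begin{remark}
Shifting $Z$ by $227a(1,\ldots,1)$ changes its law by less than $100\,a\sqrt d$ in total variation. Theorem~\ref{th:Sup} therefore also yields approximate stochastic domination: there is a coupling with $\P(W\le Z)\ge1-18000\,a\sqrt d$.
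\end{remark}

\begin{remark}
Suppose that $\Var(W)=\Sigma$ has extreme eigenvalues $0<\lambda_-\le\lambda_+$ and that the vectors $\Sigma^{-1/2}X_i$ satisfy \eqref{eq:a}. Apply Corollary~\ref{co:Cone} with the norm $\|\Sigma^{1/2}x\|_\infty$ and $b=\Sigma^{-1/2}(1,\ldots,1)$. This gives Theorem~\ref{th:Mono} for the approximation by $\mathcal N(0,\Sigma)$, with the extra factor $\sqrt{\lambda_+/\lambda_-}$.
\end{remark}

\begin{remark}
Condition \eqref{eq:a} implies $\sum_i\E|X_i|^4\le a^2d$. We do not know whether $a\sqrt d$ in Theorem~\ref{th:Mono} can be replaced by $(\sum_i\E|X_i|^4)^{1/2}$.
\end{remark}

We conclude this section with two examples involving other norms.

\begin{example}
Banaszczyk~\cite{Ban} proves that vectors of length at most $1/5$ can be signed so that their sum lies in any prescribed convex body of Gaussian measure at least $1/2$. By Markov's inequality, $\bal(\mathcal D)\le80\,a\,\E\|Z\|$ for every norm. Consider symmetric $p\times p$ matrices with the trace inner product, so that $d=p(p+1)/2$. For the operator norm, $\E\|Z\|=O(\sqrt p)$. Take for $\mathcal C$ the positive semidefinite cone and for $b$ the identity matrix. Corollary~\ref{co:Cone} gives the error $O(a\sqrt d)$ uniformly over all Borel sets which are monotone in the Loewner order.
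\end{example}

\begin{example}
Let $F_n$ be the empirical distribution function of a uniform sample from $[0,1]$. The centered and normalized counts in $m$ equal cells form a sum of our type in a space of dimension $d=m-1$, with $a=\sqrt{d/n}$. Use the largest absolute partial sum of the counts as the norm. Moving one observation changes the partial sums by plus or minus the indicator of an interval. Interval matrices are totally unimodular, so $\bal(\mathcal D)\le1$ (see \cite{Sch}, Chapter~19). Hence there is a coupling with a Brownian bridge $B$ such that
\[
\P\Bigl(\max_{k\le m}\bigl|nF_n(k/m)-nk/m-\sqrt n\,B(k/m)\bigr|>1\Bigr)\le\frac{17500\,m}{\sqrt n}.
\]
\end{example}

\section{Derivation of the bound for shifted Bernoulli sums}
\label{sc:Shift}

In this section, we fix a norm and deterministic vectors $v_1,\ldots,v_n\in\R^d$ with
\[
\sum_{i=1}^nv_iv_i^T=\Id,\qquad |v_i|\le r,\qquad \bal(\{v_1,\ldots,v_n\})\le h .
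\]
Let $V$ be the matrix with columns $v_i$. Then $VV^T=\Id$, so that $|V^Tx|=|x|$. For $A\subseteq\R^d$, put $A^h:=\{x+y;x\in A,\|y\|\le h\}$. Our goal is the following assertion.

\begin{proposition}
\label{pr:Shift}
Let $\eta$ be uniformly distributed over $\{0,1\}^n$. Then for all $u\in\R^d$ and $A\subseteq\R^d$,
\[
\P(V\eta+u\in A)\le\P(V\eta\in A^h)+62\sqrt{r^2d+|u|^2}.
\]
\end{proposition}

We shall construct a random vector $z\in\{-1,0,1\}^n$ with $\|Vz-u\|\le h$, such that the supports of two independent copies of $z$ seldom meet. To this end, we assign random costs to the indices and look for a cheap solution. We begin with fractional solutions. The first lemma adapts the argument of Dyer, Frieze and McDiarmid~\cite{DFM} to variables with upper bounds.

\begin{lemma}
\label{lm:LP}
Let $E_1,\ldots,E_n$ be independent standard exponential variables, let $0<\kappa\le1$ and $\theta\in[-\kappa,\kappa]^n$. Then
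\[
\E\min\Bigl\{\sum_iE_i|y_i|;\ y\in[-1,1]^n,\ Vy=V\theta\Bigr\}\le2\kappa d+4|\theta|^2 .
\]
\end{lemma}

\begin{proof}
After changing the signs of some of the $v_i$, we may assume that $\theta\in[0,\kappa]^n$. It suffices to bound the expectation of the minimum $M$ taken over $y\in[0,1]^n$ only.

Call $\theta$ \emph{generic} if $V\theta$ lies in none of the sets $\sum_{i\in F}v_i+L$, where $F\subseteq\{1,\ldots,n\}$ and $L$ is a proper subspace spanned by some of the $v_i$. Generic points are dense because $V$ is onto. By compactness, $M$ is lower semicontinuous in $\theta$. Thus, by Fatou's lemma, we may assume that $\theta$ is generic.

At a vertex $y$ of the feasible polytope, the vectors $v_i$ with $0<y_i<1$ are linearly independent. By genericity, they form a basis of $\R^d$. Almost surely, the minimizer $y$ is unique and is a vertex. By duality in linear programming, a feasible $y$ is optimal if and only if there is $w\in\R^d$ such that the numbers $x_i:=\langle w,v_i\rangle$ satisfy
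\begin{equation}
\label{eq:Slack}
x_i\le E_i\ \text{ if }y_i=0,\qquad x_i=E_i\ \text{ if }0<y_i<1,\qquad x_i\ge E_i\ \text{ if }y_i=1 .
\end{equation}
The equalities determine $w$ uniquely. Using \eqref{eq:Slack}, $Vy=V\theta$ and $0\le\theta_i\le1$, we get
\[
M+\sum_i(x_i-E_i)^+=\sum_iy_ix_i=\sum_i\theta_ix_i\le\sum_i\theta_i\min\{E_i,x_i^+\}+\sum_i(x_i-E_i)^+ .
\]
Hence $M\le\sum_i\theta_i\min\{E_i,x_i^+\}$. We claim that
\begin{equation}
\label{eq:Stop}
\E\min\{E_i,x_i^+\}=\P(y_i>0).
\end{equation}
Fix the costs other than $E_i$ so that the minimizer is unique for almost all values of $E_i$, and consider only such values. If $y_i>0$ for all of them, put $s:=\infty$. Otherwise, take a value for which $y_i=0$, and let $s$ be the corresponding $x_i^+$. The same pair $(y,w)$ satisfies \eqref{eq:Slack} for all $E_i\ge s$.

For $E_i<s$, the $i$-th coordinate of the minimizer is positive. Indeed, a minimizer with vanishing $i$-th coordinate stays optimal as $E_i$ grows, so it would coincide with the $y$ just chosen. It would then have the same $w$, contrary to \eqref{eq:Slack}. In all cases, therefore, $\{y_i>0\}=\{E_i<s\}$ and $\min\{E_i,x_i^+\}=\min\{E_i,s\}$ almost surely. Since $\E\min\{E_i,s\}=1-e^{-s}=\P(E_i<s)$, we obtain \eqref{eq:Stop}.

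There are $d$ fractional coordinates. For the indices with $y_i=1$, we use the inequality $\theta_i\le E_i/2+\theta_i\one(E_i<2\theta_i)$. Consequently,
\[
\E M\le\E\sum_{i;\,y_i>0}\theta_i\le\kappa d+\tfrac12\E M+2|\theta|^2 .
\]
As $\E M$ is finite, the assertion follows.
\end{proof}

The natural representation $u=V(V^Tu)$ may have large coefficients, for which Lemma~\ref{lm:LP} is too weak. We remove them by repeated random sampling.

\begin{lemma}
\label{lm:Frac}
Suppose that $\rho:=160(r^2d+|u|^2)\le1/3$. There are independent non-negative random variables $\tau_1,\ldots,\tau_n$ with $\P(\tau_i\le s)\le s$ for all $s\ge0$, such that with probability at least $1/2$, some $c\in[-1,1]^n$ satisfies
\[
Vc=u\qquad\text{and}\qquad\sum_i\tau_i|c_i|\le\rho .
\]
\end{lemma}

\begin{proof}
Put $\kappa:=16r^2\le1$ and $g_m:=2^{-m-1}$ for $m\ge1$, so that $\sum_mg_m=1/2$. Take standard exponential variables $E_i$ and variables $U_i^m$ uniform on $[0,1]$, all independent. Define
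\[
\tau_i:=\inf\bigl\{2E_i,\ U_i^1/g_1,\ U_i^2/g_2,\ldots\bigr\}.
\]
The union bound gives $\P(\tau_i\le s)\le s$.

Starting with $\theta^1:=V^Tu$, define vectors $\ell^m$, $c^m$ and $\theta^{m+1}$ recursively. If $|\theta^m_i|\le\kappa g_m$, put $\ell^m_i:=\theta^m_i$ and $c^m_i:=0$. Otherwise, put
\[
\ell^m_i:=0,\qquad p_i^m:=\min\{1,|\theta^m_i|/g_m\}\ge\kappa,\qquad c^m_i:=\frac{\theta^m_i}{p^m_i}\one(U^m_i\le p^m_i).
\]
Finally, let $\theta^{m+1}:=V^TV(\theta^m-\ell^m-c^m)$. By induction,
\begin{equation}
\label{eq:Telescope}
u=V\theta^{k+1}+\sum_{m=1}^kV(\ell^m+c^m).
\end{equation}

Given $\theta^m$, the coordinates of $\theta^m-\ell^m-c^m$ are independent and centered, with variances at most $(\theta^m_i)^2/\kappa$. Therefore $\E|\theta^{m+1}|^2\le(r^2/\kappa)\E|\theta^m|^2$, which yields
\begin{equation}
\label{eq:Decay}
\E|\theta^m|^2\le16^{1-m}|u|^2
\qquad\text{and}\qquad
\sum_{m\ge1}\frac{\E|\theta^m|^2}{g_m^2}\le22|u|^2 .
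\end{equation}
Since $\tau_i\le U_i^m/g_m$ and $\E[U\one(U\le p)]=p^2/2$ for uniform $U$, it follows that
\begin{equation}
\label{eq:Heavy}
\sum_{m\ge1}\E\sum_i\tau_i|c^m_i|\le\sum_{m\ge1}\frac{\E|\theta^m|^2}{2g_m^2}\le11|u|^2 .
\end{equation}

The vector $\ell:=\sum_m\ell^m$ is independent of the variables $E_i$. It satisfies $|\ell_i|\le\kappa/2$ and, by \eqref{eq:Decay} and Minkowski's inequality, $\E|\ell|^2\le\frac{16}9|u|^2$. Apply Lemma~\ref{lm:LP} conditionally on $\ell$ with $\theta=2\ell$, and let $c^0$ be one half of a minimizer. Then $|c^0_i|\le1/2$, $Vc^0=V\ell$ and
\begin{equation}
\label{eq:Light}
\E\sum_i\tau_i|c^0_i|\le32r^2d+29|u|^2 .
\end{equation}

By \eqref{eq:Decay}, we have $|\theta^m|\le g_m$ for all $m$, except with probability at most $22|u|^2<1/4$. On this event, $|c^m_i|\le g_m$ for all $m\ge1$. Hence $c:=\sum_{m\ge0}c^m$ lies in $[-1,1]^n$, and $Vc=u$ by \eqref{eq:Telescope}. By \eqref{eq:Heavy} and \eqref{eq:Light}, the expectation of $\sum_{m\ge0}\sum_i\tau_i|c_i^m|$ is at most $\rho/4$. This sum therefore exceeds $\rho$ with probability at most $1/4$.
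\end{proof}

Next, we pass to integer solutions. We use the rounding scheme of Lov\'asz, Spencer and Vesztergombi~\cite{LSV}, along with the familiar observation that it can respect one linear inequality.

\begin{lemma}
\label{lm:Round}
For all $c\in[-1,1]^n$ and $\tau\in[0,\infty)^n$, there is $z\in\{-1,0,1\}^n$ such that $\|Vz-Vc\|\le h$ and $\sum_i\tau_i|z_i|\le\sum_i\tau_i|c_i|$.
\end{lemma}

\begin{proof}
The balancing constant is unaffected by changes of sign, so we may assume that $c\in[0,1]^n$. There are only finitely many candidates for $z$, so by approximation, we may also assume that all $c_i$ are multiples of $2^{-k}$ for some $k\ge1$.

Let $F$ be the set of indices for which $2^kc_i$ is odd. Choose signs with $\|\sum_{i\in F}\varepsilon_iv_i\|\le h$. Reversing all of them if necessary, we may assume that $\sum_{i\in F}\varepsilon_i\tau_i\le0$. Add $2^{-k}\varepsilon_i$ to $c_i$ for each $i\in F$. The new vector lies in $[0,1]^n$, its coordinates are multiples of $2^{1-k}$, its cost is no larger, and $Vc$ has moved by at most $2^{-k}h$. After $k$ such steps, we arrive at the desired $z$.
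\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:Shift}]
Let $\rho$ be as in Lemma~\ref{lm:Frac}. If $\rho>1/3$, the asserted error exceeds one. Otherwise, by Lemmas~\ref{lm:Frac} and~\ref{lm:Round}, there is an event $G$ with $\P(G)\ge1/2$ on which we can choose $z=z(\tau)\in\{-1,0,1\}^n$, with support $Q$, such that
\[
\|Vz-u\|\le h\qquad\text{and}\qquad\sum_{i\in Q}\tau_i\le\rho .
\]

Let $(\tau',G',Q')$ be an independent copy of $(\tau,G,Q)$. Put
\[
N:=\#\{i\in Q;\tau_i'\le\tau_i\},\qquad N':=\#\{i\in Q';\tau_i\le\tau_i'\}.
\]
Then $\#(Q\cap Q')\le N+N'$, so that $2^{\#(Q\cap Q')}\le(4^N+4^{N'})/2$. On $G$, we have
\[
\E(4^N\mid\tau)\le\prod_{i\in Q}(1+3\tau_i)\le e^{3\rho}\le1+6\rho .
\]
By symmetry, it follows that
\begin{equation}
\label{eq:Spread}
\E\bigl[2^{\#(Q\cap Q')}-1\bigm|G\cap G'\bigr]\le4\,\E\bigl[(4^N-1)\one_G\bigr]\le24\rho .
\end{equation}

Now draw $z$ from its conditional law given $G$. Define $\eta^0\in\{0,1\}^n$ by $\eta^0_i:=\one(z_i=-1)$ for $i\in Q$, and by independent fair coin tosses for $i\notin Q$. Then $\eta^1:=\eta^0+z$ also belongs to $\{0,1\}^n$.

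We compare $\eta^0$ and $\eta^1$ with $\eta$ by the usual second moment computation for mixtures. Given $z$, the density of either vector with respect to the uniform law equals $2^{\#Q}$ on a subcube with the coordinates in $Q$ fixed, and vanishes elsewhere. The product of two such densities has mean at most $2^{\#(Q\cap Q')}$. By \eqref{eq:Spread}, the $\chi^2$-divergence of either vector from $\eta$ is at most $24\rho$. The total variation distance is thus at most
\[
\tfrac12\sqrt{24\rho}\le31\sqrt{r^2d+|u|^2}.
\]
It remains to observe that $V\eta^0+u\in A$ implies $V\eta^1=V\eta^0+Vz\in A^h$.
\end{proof}

\section{Derivation of the Gaussian coupling}
\label{sc:Coupling}

We return to the random vectors of Section~\ref{sc:Intro} and prove Theorem~\ref{th:Norm}. Put $\delta:=a\sqrt d$. Let $(X_i')$ be an independent copy of $(X_i)$ and let $D_i:=X_i'-X_i$. Since
\[
|D_i|^2\langle D_i,u\rangle^2\le4\bigl(|X_i|^2+|X_i'|^2\bigr)\bigl(\langle X_i,u\rangle^2+\langle X_i',u\rangle^2\bigr),
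\]
condition \eqref{eq:a} implies
\begin{equation}
\label{eq:D}
\sum_i\E\bigl[|D_i|^2D_iD_i^T\bigr]\preceq16a^2\Id
\qquad\text{and}\qquad
\sum_i\E|D_i|^4\le16\delta^2 .
\end{equation}
Here $\preceq$ is the positive semidefinite order. We denote the Hilbert--Schmidt norm by $\|\cdot\|_\HS$.

We need a Euclidean coupling. For identically distributed summands, the following lemma is, up to the constant, a consequence of a result of Bonis~\cite{Bon}. We adapt his exchangeable pair argument. The interpolation is Slepian's, parametrized by an angle as in Rai\v c~\cite{Rai}.

\begin{lemma}
\label{lm:Wass}
Under \eqref{eq:a}, there is a coupling with $\E|W-Z|\le22\delta$.
\end{lemma}

\begin{proof}
By Kantorovich--Rubinstein duality, it suffices to bound $|\E f(Z)-\E f(W)|$ for smooth $f$ with $|\nabla f|\le1$. Take $Z$ independent of all $X_i$ and $X_i'$. Differentiate $\E f(W\cos\alpha+Z\sin\alpha)$ over $0<\alpha<\pi/2$ and substitute $\sigma=\tan\alpha$. This gives
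\begin{equation}
\label{eq:Interp}
\bigl|\E f(Z)-\E f(W)\bigr|\le\int_0^\infty\frac{\sigma S(\sigma)}{(1+\sigma^2)^{3/2}}\,\mathrm d\sigma,
\end{equation}
where $S(\sigma):=|\E\langle\varphi(W+\sigma Z),W-Z/\sigma\rangle|$ and $\varphi(x):=\nabla f(x\cos\alpha)$. Since $|\varphi|\le1$, we have $S(\sigma)\le\sqrt d\,(1+1/\sigma)$. The range $\sigma\le a$ thus contributes at most $2\delta$.

For $\sigma>a$, put
\[
\chi_i:=\one(|D_i|\le\sigma),\qquad
L_i:=\exp\Bigl(\frac{\langle D_i,Z\rangle}\sigma-\frac{|D_i|^2}{2\sigma^2}\Bigr),\qquad
R_i:=L_i-1-\frac{\langle D_i,Z\rangle}\sigma .
\]
Exchanging $X_i$ with $X_i'$, and then shifting the Gaussian variable, we find that
\[
\E\langle\varphi(W+\sigma Z),\chi_iD_i\rangle
=-\E\langle\varphi(W+D_i+\sigma Z),\chi_iD_i\rangle
=-\E\langle\varphi(W+\sigma Z),\chi_iL_iD_i\rangle .
\]
In the definition of $S(\sigma)$, we may therefore add $\frac12\sum_i\chi_i(1+L_i)D_i$ to $W-Z/\sigma$. We may also subtract $\sum_iX_i'$, which is centered and independent of $(W,Z)$. As a result, $S(\sigma)\le\E|T_1|+\E|T_2|+\E|T_3|$, where
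\[
T_1:=\sum_i(1-\chi_i)D_i,\qquad
T_2:=\Bigl(\frac12\sum_i\chi_iD_iD_i^T-\Id\Bigr)\frac Z\sigma,\qquad
T_3:=\frac12\sum_i\chi_iR_iD_i .
\]

The summands of $T_1$ are independent and symmetric, so $\E|T_1|^2\le16\delta^2/\sigma^2$ by \eqref{eq:D}. The matrix in $T_2$ has mean $-\frac12\sum_i\E[(1-\chi_i)D_iD_i^T]$, whose operator norm is at most $8a^2/\sigma^2$. Its variance in the Hilbert--Schmidt norm is at most $4\delta^2$. Hence
\[
\E|T_1|\le\frac{4\delta}\sigma,\qquad \E|T_2|\le\frac{2\delta}\sigma+\frac{8a\delta}{\sigma^3}.
\]

To estimate $T_3$, put $s_i:=|D_i|^2/\sigma^2$ and let $R_i^\circ$ be the odd part of $R_i$ as a function of $D_i$. For $s_i\le1$, integration over $Z$ gives
\[
\E(R_i^2\mid D_i)=e^{s_i}-1-s_i\le s_i,\qquad
\E\bigl((R_i^\circ)^2\mid D_i\bigr)=\sinh s_i-s_i\le s_i^3/4 .
\]
Given $Z$, the summands of $T_3$ are independent. Therefore
\[
\E\bigl|T_3-\E(T_3\mid Z)\bigr|^2\le\frac14\sum_i\E\bigl[|D_i|^2s_i\bigr]\le\frac{4\delta^2}{\sigma^2}.
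\]
By symmetry of $D_i$, we may replace $R_i$ with $R_i^\circ$ in $\E(T_3\mid Z)$. For a unit vector $u$, the Cauchy--Schwarz inequality and \eqref{eq:D} then yield
\[
\bigl\langle\E(T_3\mid Z),u\bigr\rangle^2\le4a^2\sum_i\E\Bigl(\frac{\chi_i(R_i^\circ)^2}{|D_i|^2}\Bigm|Z\Bigr),
\]
where $0/0:=0$. The right-hand side does not depend on $u$, and its expectation is at most $16a^2\delta^2/\sigma^6$. Thus $\E|T_3|\le2\delta/\sigma+4a\delta/\sigma^3$.

Altogether, $S(\sigma)\le8\delta/\sigma+12a\delta/\sigma^3$. The range $\sigma>a$ in \eqref{eq:Interp} contributes at most
\[
8\delta\int_0^\infty(1+\sigma^2)^{-3/2}\,\mathrm d\sigma+12a\delta\int_a^\infty\sigma^{-2}\,\mathrm d\sigma=20\delta. \qedhere
\]
\end{proof}

We shall also use the elementary bound
\begin{equation}
\label{eq:GaussShift}
\bigl|\P(Z+x\in A)-\P(Z\in A)\bigr|\le|x|/\sqrt{2\pi},
\end{equation}
which holds for all Borel sets $A$ and all $x\in\R^d$.

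\begin{proof}[Proof of Theorem~\ref{th:Norm}]
Put $h:=\bal(\mathcal D)$. We may assume that $h<\infty$ and $\delta\le1/2$. By Strassen's theorem~\cite{Str}, the desired coupling exists provided that
\begin{equation}
\label{eq:Strassen}
\P(Z\in A)\le\P(W\in A^h)+17500\,\delta
\end{equation}
for every closed set $A$. Fix such a set.

First, we split the summands by random signs, as is done in Ling~\cite{Ling}. For independent symmetric signs $\varepsilon_i$,
\[
\E\Bigl\|\sum_i\varepsilon_i\Var(X_i)\Bigr\|_\HS^2\le\sum_i\bigl(\E|X_i|^2\bigr)^2\le\delta^2\le\frac14 .
\]
Hence the indices can be divided into two sets $I$ and $J$, such that the corresponding sums $W_I$ and $W_J$ have covariance matrices $\Sigma_I$ and $\Sigma_J$ between $\frac14\Id$ and $\Id$.

The vectors $\Sigma_I^{-1/2}X_i$, $i\in I$, satisfy \eqref{eq:a} with $4a$ in place of $a$, and similarly for $J$. By Lemma~\ref{lm:Wass}, there are independent pairs $(W_I,Z_I)$ and $(W_J,Z_J)$, where $Z_I\sim\mathcal N(0,\Sigma_I)$ and $Z_J\sim\mathcal N(0,\Sigma_J)$, such that
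\[
\E|W_I-Z_I|\le88\delta,\qquad\E|W_J-Z_J|\le88\delta .
\]
Condition on the second pair and apply \eqref{eq:GaussShift} to $\Sigma_I^{-1/2}Z_I$. Since $2/\sqrt{2\pi}<1$, we obtain
\begin{equation}
\label{eq:Half}
\P(Z\in A)\le\P(Z_I+W_J\in A)+88\delta .
\end{equation}

Next, we use $W_J$ to absorb the error $U:=Z_I-W_I$. Represent $W_J$ in distribution as $\sum_{i\in J}(X_i+\eta_iD_i)$, where the $\eta_i$ are independent and uniform on $\{0,1\}$, and independent of everything else. Put
\[
J':=\{i\in J;|D_i|\le8a\},\qquad\Gamma:=\sum_{i\in J'}D_iD_i^T .
\]
By \eqref{eq:D}, we have $\E\Gamma\succeq2\Sigma_J-\frac14\Id\succeq\frac14\Id$ and $\E\|\Gamma-\E\Gamma\|_\HS^2\le16\delta^2$. Consequently, $\Gamma\succeq\frac18\Id$ except with probability at most $1024\delta^2\le512\delta$.

Condition on $(W_I,Z_I)$, on $X_i$ and $X_i'$ for $i\in J$, and on $\eta_i$ for $i\in J\setminus J'$. Suppose that $\Gamma\succeq\frac18\Id$. Apply Proposition~\ref{pr:Shift} with
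\[
v_i:=\Gamma^{-1/2}D_i\quad(i\in J'),\qquad r:=8\sqrt8\,a,\qquad u:=\Gamma^{-1/2}U
\]
and with the norm $x\mapsto\|\Gamma^{1/2}x\|$. Almost surely, $D_i\in\mathcal D$ for all $i\in J'$, so the balancing constant of the $v_i$ in this norm is at most $h$. Thus the conditional probability of $\{W_I+U+W_J\in A\}$ exceeds that of $\{W_I+W_J\in A^h\}$ by at most $62\sqrt8\,(8\delta+|U|)$. Taking expectations, we arrive at
\[
\P(Z_I+W_J\in A)\le\P(W\in A^h)+512\delta+62\sqrt8\cdot96\,\delta .
\]
Together with \eqref{eq:Half}, this gives \eqref{eq:Strassen}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:Cone}]
Put $h:=\bal(\mathcal D)$ and take the coupling from Theorem~\ref{th:Norm}. If $\|W-Z\|\le h$, then both vectors $hb\pm(W-Z)$ lie in $\mathcal C$. On this event, $Z-hb\in A$ implies $W\in A$, which in turn implies $Z+hb\in A$. Now apply \eqref{eq:GaussShift}.
\end{proof}

\section{Derivation of the bounds for monotone sets and the maximum norm}
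\label{sc:Mono}

Here we prove Theorems~\ref{th:Mono} and~\ref{th:Sup} and Proposition~\ref{pr:Lower}. We start with Theorem~\ref{th:Komlos}. The next lemma and its proof follow Karingula and Lovett~\cite{KL}.

Let $F$ be a finite subset of a Euclidean space. Equip $\R^d\times F$ with the product of the Lebesgue and the counting measure, and identify $v\in\R^d$ with $(v,0)$. For a probability density $p$ on this space, put
\[
\omega(p,v):=\frac12\int|p(x+v)-p(x)|\,\mathrm dx .
\]

\begin{lemma}
\label{lm:Split}
Suppose that $p$ has bounded support and mean $\mu$, and that $\omega(p,6v_i)\le1/3$ for $i=1,\ldots,m$. Then there are signs such that $\mu+\sum_i\varepsilon_iv_i$ lies in the convex hull of $\{p>0\}$.
\end{lemma}

\begin{proof}
We use induction on $m$, simultaneously for all $F$. For $m=0$, the mean lies in every convex set of full measure. For $m\ge1$, put $v:=3v_m$ and define a density on $\R^d\times F\times\{0,1\}$ by
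\[
p'(x,0):=\tfrac12\max\{p(x+v),p(x-v)\},\qquad p'(x,1):=\tfrac12\min\{p(x+v),p(x-v)\}.
\]
Its mean is $(\mu,\beta)$, where $\beta=\frac12(1-\omega(p,2v))\ge1/3$. Sorting a pair of numbers is a contraction in the $\ell_1$-norm, so $\omega(p',\cdot)\le\omega(p,\cdot)$. By the induction hypothesis, there are signs and a convex combination such that
\[
\Bigl(\mu+\sum_{i<m}\varepsilon_iv_i,\ \beta\Bigr)=\sum_j\lambda_j(x_j,k_j),\qquad p'(x_j,k_j)>0 .
\]

If $k_j=0$, move $x_j$ to one of the points $x_j\pm v$ at which $p$ is positive. This moves the convex combination by $sv$, where $|s|\le1-\beta\le2/3$. If $k_j=1$, then $p$ is positive at both points, so we may move $x_j$ anywhere between them. These moves can add any $tv$ with $|t|\le\beta$. Choose the sign $\varepsilon_m$ so that $|\varepsilon_m/3-s|\le1/3$, and take $t:=\varepsilon_m/3-s$. The total displacement is then $\varepsilon_mv_m$.
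\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Komlos}]
Let $R:=9\pi$. Put $\psi(x):=\prod_jR^{-1/2}\cos(\pi x_j/2R)$ on $[-R,R]^d$, and $\psi:=0$ elsewhere. Then $p:=\psi^2$ is a continuously differentiable density with mean zero. By the Cauchy--Schwarz inequality,
\[
\omega(p,v)\le\frac12\int|\langle\nabla p,v\rangle|\le\Bigl(\int\langle\nabla\psi,v\rangle^2\Bigr)^{1/2}=\frac{\pi|v|}{2R}=\frac{|v|}{18}.
\]
Lemma~\ref{lm:Split} thus provides signs with $\sum_i\varepsilon_iv_i\in[-R,R]^d$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:Mono} and~\ref{th:Sup}]
For the maximum norm, Theorem~\ref{th:Komlos} gives $\bal(\mathcal D)\le72\pi a<227a$. Theorem~\ref{th:Sup} now follows from Theorem~\ref{th:Norm}. Theorem~\ref{th:Mono} follows from Corollary~\ref{co:Cone} with $\mathcal C=[0,\infty)^d$ and $b=(1,\ldots,1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:Lower}]
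In Part~(1), the sum $W$ takes values in the lattice $a\mathbb Z^d$. The monotone sets
\[
A:=\Bigl\{x;\sum_j\lfloor x_j/a\rfloor\ge0\Bigr\}
\qquad\text{and}\qquad
A':=\Bigl\{x;\sum_j\lceil x_j/a\rceil\ge0\Bigr\}
\]
contain the same lattice points. With $N:=\sum_j\lfloor Z_j/a\rfloor$, we therefore have
\[
2\Delta(W)\ge\P(Z\in A'\setminus A)=\P(-d\le N\le-1).
\]

The law of $\lfloor Z_j/a\rfloor$ is log-concave on $\mathbb Z$ and symmetric about $-1/2$. Hence the law of $N$ is log-concave and symmetric about $-d/2$. In particular, no set of $d$ integers carries more mass than $\{-d,\ldots,-1\}$. The standard deviation of $N$ is at most $s:=\sqrt d\,(1/a+1/2)=\sqrt n+\sqrt d/2$. By Chebyshev's inequality, some set of at most $4s+1\le7\max\{\sqrt n,d\}$ integers carries mass at least $3/4$. It follows that
\[
2\Delta(W)\ge\frac34\cdot\frac d{7\max\{\sqrt n,d\}}\ge\frac1{10}\min\Bigl\{1,\frac d{\sqrt n}\Bigr\}.
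\]

If $a\le1$, the density of $Z_1/a$ modulo one differs from $1$ by at most $2\sum_{k\ge1}e^{-2\pi^2k^2}<1/3$. Thus $Z_1$ is farther than $a/4$ from $a\mathbb Z$ with probability at least $1/3$. This proves Part~(1).

For Part~(2), let $\zeta_{ij}$, $i\le m$, $j\le d$, be independent variables taking the values $2$ and $-1$ with probabilities $1/3$ and $2/3$. Take $\zeta_{ij}e_j/\sqrt{2m}$ as the summands. They have length at most $a$. The coordinates of $W$ are independent and identically distributed, with unit variance, third moment $a/2$ and lattice span $3a/2$.

Let $\phi$ denote the standard normal density. Fix $t>0$ with $(t^2-1)/12\ge K+3$, and put $p:=\P(Z_1>t)<1/2$. In Esseen's one-term expansion for lattice distributions~\cite{Ess}, the periodic term is bounded by $\phi$ times half the span. As $m\to\infty$, the expansion gives
\[
p':=\P(W_1>t+Ka)\ge p+a\phi(t)\Bigl(\frac{t^2-1}{12}-\frac34-K\Bigr)+o(a).
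\]
Hence $p'\ge p+a\phi(t)$ for all $m\ge m_0$, where $m_0$ depends only on $K$.

If $\|W-Z\|_\infty\le Ka$, then $\#\{j;W_j>t+Ka\}\le\#\{j;Z_j>t\}$. Let $k:=\lceil dp\rceil$ and $H(q):=\P(\mathrm{Bin}(d,q)\ge k)$. For every coupling, we then have
\[
\P\bigl(\|W-Z\|_\infty>Ka\bigr)\ge H(p')-H(p).
\]
The derivative of $H$ equals $d\,\P(\mathrm{Bin}(d-1,q)=k-1)$. By Stirling's formula, it is at least $c'\sqrt d$ for $p\le q\le p+1/(4\sqrt d)$, where $c'>0$ depends only on $p$. Therefore $H(p')-H(p)\ge c'\min\{1/4,\phi(t)a\sqrt d\}$, which proves Part~(2).
\end{proof}

\end{document}
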